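\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[margin=1.02in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cY}{\mathcal Y}
\newcommand{\hX}{\widehat X}
\newcommand{\hf}{\widehat f}
\newcommand{\sL}{\mathsf L}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sn}{\mathsf n}
\newcommand{\se}{\mathsf e}
\newcommand{\ep}{\varepsilon}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
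\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The measure of maximal entropy for holomorphic correspondences]{The measure of maximal entropy for holomorphic correspondences on compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37F80, 37F05, 32U40, 37A25, 37A35}
\keywords{Holomorphic correspondences, Green currents, measure of maximal entropy, Bernoulli property, exponential mixing}

\begin{document}

\begin{abstract}
Let $f$ be a holomorphic correspondence with holomorphic adjoint on a compact K\"ahler manifold of any dimension. Suppose that $f$ has simple action on cohomology. We prove that the shift on the space of orbits of $f$ has exactly one measure of maximal entropy. This measure is Bernoulli and exponentially mixing of all orders, and H\"older observables satisfy the almost sure invariance principle. No condition is imposed on the critical set, on the local multiplicities, or on the competing invariant measures. We also show that, for irreducible correspondences on surfaces, the inequality $d_1>\max\{d_0,d_2\}$ implies our cohomological assumption.
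\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

A principal reason for studying Green currents is that their intersection should be the central invariant measure of the system. For polynomial automorphisms of $\C^2$, Bedford, Lyubich, and Smillie proved that $T^+\wedge T^-$ is the unique measure of maximal entropy, has a local product structure, and is Bernoulli \cite{BLS93}. For automorphisms of compact K\"ahler manifolds with simple action on cohomology, the measure and its uniqueness were obtained in \cite{Can01,DS10a,dTD12}, and exponential mixing in \cite{DS10b,BD23}. See \cite{DDG10,dTV10} for meromorphic maps. Recently, Luo and Zhou gave a criterion for uniqueness and for the Bernoulli property of meromorphic maps, within the class of measures which integrate the logarithm of the distance to the critical and indeterminacy sets \cite{LZ26}.

Much less is known for holomorphic correspondences. Dinh and Sibony constructed an equilibrium measure when the topological degree dominates \cite{DS06}, and bounded the entropy by the dynamical degrees \cite{DS08}. Uniqueness results for certain correspondences on $\Pb^1$ can be found in \cite{SS26}. When an intermediate degree dominates, the existing theory concerns the Green currents. They were constructed in \cite{DNV18,LV26a}. Luo and Vergamini proved exponential convergence towards them under an assumption on local multiplicities \cite{LV26a}, and showed that they are woven on projective surfaces \cite{LV26b}. In this paper we pass from the currents to the ergodic theory, in every dimension.

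\medskip

Let $(X,\omega)$ be a connected compact K\"ahler manifold of dimension $k\ge1$. We consider a correspondence $f$ on $X$ such that $f$ and its adjoint $f^{-1}$ are both holomorphic. Its graph is a cycle $\sum_j\Gamma_j$ in $X\times X$, and the two projections $\pi_1,\pi_2$ are finite and onto on each irreducible component $\Gamma_j$. Components are repeated according to multiplicity, and $\Gamma$ denotes their disjoint union. The dynamical degree $d_j$ is the spectral radius of $f^*$ on $H^{j,j}(X,\R)$. We say that $f$ has \emph{simple action on cohomology} if some degree $d:=d_p$ is larger than all the others, is a simple eigenvalue on $H^{p,p}(X,\R)$, and is the only eigenvalue of modulus $d$ there. We set $q:=k-p$.

As in \cite{DS08}, the dynamical system defined by $f$ is the left shift $\hf$ on the compact \emph{space of orbits}
\[
\hX:=\{(\gamma_i)\in\Gamma^\Z:\ \pi_2(\gamma_{i-1})=\pi_1(\gamma_i)\text{ for all }i\},
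\]
with the distance $\sum_i2^{-|i|}\dist(\gamma_i,\gamma_i')$. The position at time $i$ is $x_i:=\pi_1(\gamma_i)$. Let $\Gamma_{a,b}$ be the $k$-dimensional variety of orbit segments $(\gamma_a,\dots,\gamma_{b-1})$ from time $a$ to time $b$, with $\Gamma_{a,a}=X$. It carries the forms $\omega_i:=x_i^*\omega$, $a\le i\le b$, and the positive measure
\[
m_{a,b}:=d^{a-b}\,\omega_a^q\wedge\omega_b^p .
\]
The image of $m_{-n,n}$ under $x_0$ is the product of $d^{-n}(f^n)^*\omega^p$ and $d^{-n}(f^n)_*\omega^q$, which converge to multiples of the Green currents $T^+$ and $T^-$. Our main theorem is as follows.

\begin{theorem}\label{thm:main}
Let $f$ be a correspondence on a compact K\"ahler manifold such that $f$ and $f^{-1}$ are holomorphic, and suppose that $f$ has simple action on cohomology. As $a\to-\infty$ and $b\to+\infty$, the measures $m_{a,b}$ converge, on continuous functions of finitely many coordinates, to a positive multiple of an $\hf$-invariant probability measure $\mu$ on $\hX$. The entropy of $\mu$ is $\log d$, and every other $\hf$-invariant probability measure has strictly smaller entropy.
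\end{theorem}

The second theorem is a global and quantitative product structure. It says that the past of a random orbit and the future of an independent one can be glued together by a true orbit.

\begin{theorem}\label{thm:glue}
Under the same assumptions, there are $C>0$, $0<\rho<1$, and random orbits $\hat x,\hat y,\hat z$ on one probability space, each with law $\mu$, such that $\hat y$ and $\hat z$ are independent and
\[
\mathbb E\bigl[\dist(\hf^{-n}\hat x,\hf^{-n}\hat y)+\dist(\hf^{n}\hat x,\hf^{n}\hat z)\bigr]\le C\rho^n\qquad\text{for all }n\ge0.
\]
\end{theorem}

\begin{corollary}\label{cor:stat}
Under the same assumptions, the following hold.
\begin{enumerate}
\item The system $(\hX,\hf,\mu)$ is isomorphic to a Bernoulli shift.
\item For $\eta$-H\"older functions $\varphi_0,\dots,\varphi_r$ on $\hX$, with $0<\eta\le1$, and integers $n_0\le\dots\le n_r$,
\[
\Bigl|\mu\Bigl(\prod_j\varphi_j\circ\hf^{n_j}\Bigr)-\prod_j\mu(\varphi_j)\Bigr|\le C_{r,\eta}\,\rho^{\frac\eta2\min_j(n_{j+1}-n_j)}\prod_j\|\varphi_j\|_{\mathcal C^\eta}.
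\]
\item The centred Birkhoff sums of a H\"older map $\hX\to\R^m$ satisfy the central limit theorem and the almost sure invariance principle, with a possibly degenerate covariance and with error $o(n^{1/4+\ep})$ for every $\ep>0$.
\end{enumerate}
\end{corollary}

These results apply to all correspondences considered in \cite{LV26b}, in particular to the complete intersections constructed there on every projective surface.

The proofs known for automorphisms use bounded derivatives or H\"older super-potentials, and correspondences need not have either. Moreover, there may be invariant currents other than $T^+$. For instance, $(z,w)\mapsto(z^2,\pm\sqrt w)$ on $\Pb^1\times\Pb^1$ satisfies our assumptions with $d=4$, and $f^*[z=0]=4[z=0]$. We work instead with smooth forms on the varieties $\Gamma_{a,b}$. A $\ddc$-lemma for finite maps allows us to control the iterates of positive forms which are not closed. This develops the $\ddc$-method of Dinh and Sibony \cite{DS06,DS10a}.

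For Theorem~\ref{thm:glue}, we view $\Gamma_{-n,n}$ as the preimage of the diagonal of $X\times X$ in $\Gamma_{-n,0}\times\Gamma_{0,n}$, and integrate by parts against a Green form of the diagonal. Derivatives of the test function at time $i$ then appear with a coefficient which is exponentially small in $|i|$. We can therefore test arbitrary events of the past and the future, after smoothing them at an exponentially small scale.

For the uniqueness of $\mu$, we follow the general plan of \cite{Gro03,BrD01}, and show that the orbit segments typical for a measure $\nu\neq\mu$ occupy an exponentially small part of the volume of $\Gamma_{0,n}$. The main step is Proposition~\ref{prop:block}. It provides a weight on segments of a fixed length whose logarithm has $\nu$-mean greater than $-1$, and which multiplies the mass of \emph{every} weighted form by at most $e^{-3}$. Exceptional currents are eliminated by penalizing very close visits to the branch locus. The penalty can be chosen almost plurisubharmonic, and this is why we need no integrability assumption on $\nu$.

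\begin{remark}
Unlike a smooth map, a holomorphic correspondence need not have any measure of maximal entropy. Example~\ref{ex:none} shows this when $d_0=d_1$ on $\Pb^1$.
\end{remark}

\noindent\textbf{Outline of the paper.} Section~\ref{sec:prel} collects the tools and proves the $\ddc$-lemma. Section~\ref{sec:chains} estimates iterates of non-closed forms and constructs $\mu$. Theorem~\ref{thm:glue} and Corollary~\ref{cor:stat} are proved in Section~\ref{sec:glue}, and Theorem~\ref{thm:main} in Section~\ref{sec:main}. The Appendix treats surfaces and contains Example~\ref{ex:none}.

\section{Preliminaries}\label{sec:prel}

Positivity of forms is meant in the strong sense. Constants $C,c>0$ depend only on $(X,\omega,f)$, unless a subscript or the context indicates otherwise. We omit obvious pullbacks. A form on an analytic subset of a manifold is \emph{smooth} if it is the restriction of a smooth form. A \emph{cylinder function} on $\hX$ is a smooth function on some $\Gamma_{a,b}$.

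\subsection{Fibre products and direct images}

Let $Y$ be a compact complex space of pure dimension with a holomorphic map to $X$. The fibre product $\Gamma\times_XY$, taken with respect to $\pi_1$ or $\pi_2$, is finite over $Y$ and is locally defined by $k$ equations in $\Gamma\times Y$. Hence it has pure dimension $\dim Y$, and each of its components covers a component of $Y$. By induction, $\Gamma_{a,b}$ has pure dimension $k$, each $x_i$ is finite and onto on every component, and the preceding remark applies to $\Gamma_{a,b}\times_XY$.

Let $\cE$ be the space of direct images $\pi_*\xi$, where $\xi$ is a smooth form on such a space $Y$, possibly disconnected with parts of different dimensions, and $\pi:Y\to X$ is holomorphic and onto on every component. By resolution of singularities, $\pi_*\xi$ is an $L^1$ form which is smooth on a dense Zariski open set. Products and inequalities in $\cE$ are understood pointwise on such a set, and $f^*$, $f_*$ are defined there by summing over local branches. Taking the dominant components of fibre products shows that $\cE$ is stable under wedge products, $f^*$ and $f_*$. It is also stable under $\partial$ and $\bar\partial$, and $\int_X\mathrm d\zeta=0$ for $\zeta\in\cE$. Thus
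\[
\int_X\zeta\wedge\ddc\zeta'=\int_X\ddc\zeta\wedge\zeta'\qquad\text{and}\qquad\int_Xf^*\zeta\wedge\zeta'=\int_X\zeta\wedge f_*\zeta'\qquad\text{for }\zeta,\zeta'\in\cE.
\]
We set
\[
L:=d^{-1}f^*,\qquad L':=d^{-1}f_*,\qquad\alpha:=\omega+f^*\omega+f_*\omega.
\]
We identify cohomology classes with harmonic forms, and write $\sL,\sL'$ for the actions of $L,L'$ on them. These two actions are adjoint.

Fix a non-empty proper analytic set $Z\subset X$ over whose complement $\pi_1,\pi_2:\Gamma\to X$ are unramified coverings, and put $\delta:=\dist(\cdot,Z)$. By the \L ojasiewicz inequality, the fibres of $\pi_1$ and $\pi_2$, counted with multiplicity, are H\"older continuous functions of the base point. In particular, a branch of $f^{\pm1}$ at $x\notin Z$ extends to the ball $B(x,c\delta(x))$ and maps it into one chart. By Cauchy's inequality, after decreasing $c$, its derivative is at most $C/\delta(x)$ on this ball. Hence $\alpha\le C\delta^{-2}\omega$.

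Patching the squared norms of local equations of $Z$ as in \cite[Lemma~2.1]{DP04}, and taking a power, we get a smooth function $\chi:X\to[0,1/4]$ vanishing exactly on $Z$ such that
\begin{equation}\label{eq:chi}
\ddc\log\chi\ge-C\omega,\qquad\chi\le C\delta^{2k},\qquad\text{and so}\quad\chi\,\alpha^j\le C\omega^j\ \text{ for }j\le k.
\end{equation}
The first inequality also holds for $\log(\chi+\ep)$, uniformly in $\ep>0$.

\subsection{A \texorpdfstring{$\ddc$}{ddc}-lemma for finite maps}

The point of the next lemma is that the potential is dominated by a closed positive form.

\begin{lemma}\label{lem:ddc}
Let $\beta$ be a real harmonic $(j,j)$-form, $j\ge1$. There is $V\in\cE$ such that
\[
L\beta=\sL\beta+\ddc V,\qquad\pm V\le C\|\beta\|\,\alpha^{j-1}.
\]
If $j=1$, then $V$ is H\"older continuous. The same holds for $L'$.
\end{lemma}

\begin{proof}
For a double complex of sheaves $\cA$, let $\cL(\cA)$ be the complex
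\[
\cdots\to\bigoplus_{\substack{r+s=2j-3\\ r,s<j}}\cA^{r,s}\to\cA^{j-1,j-1}\xrightarrow{\ \ddc\ }\cA^{j,j}\to\bigoplus_{\substack{r+s=2j+1\\ r,s\ge j}}\cA^{r,s}\to\cdots,
\]
whose unlabelled arrows are induced by $\mathrm d$. If $\cA$ consists of the smooth forms on a complex manifold, then the sums of holomorphic and antiholomorphic forms of degree less than $j$ make up a subcomplex $\mathcal S$, and $\mathcal S\to\cL(\cA)$ is a quasi-isomorphism \cite[Chapter~VI, \S12.1]{Dem}, \cite[\S4]{Sch07}.

Apply this to the ambient manifold of $\Gamma$, which is a disjoint union of copies of $X\times X$. Restrict the sheaves topologically to $\Gamma$, and take direct images under the finite map $\pi_1|_\Gamma$. Both operations are exact, so we get a quasi-isomorphism $\mathcal S'\to\cL(\cA')$ on $X$. The trace $\xi\mapsto(\pi_1)_*(\xi\wedge[\Gamma])$ maps $\cA'$ to the sheaf of currents modulo smooth forms on $X$. It is $\mathcal C^\infty_X$-linear and commutes with $\partial$ and $\bar\partial$. Let $\cQ$ be its image. The trace of a holomorphic form is a $\bar\partial$-closed current of type $(r,0)$, hence is smooth. Thus $\cL(\cA')\to\cL(\cQ)$ vanishes on $\mathcal S'$, and induces zero on hypercohomology.

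Both complexes consist of fine sheaves, so their hypercohomology is computed by global sections. Therefore the image of the cocycle $d^{-1}\pi_2^*\beta$ is the $\ddc$ of a global section of $\cQ^{j-1,j-1}$. By a partition of unity, this section is the trace $V$ of a smooth form $v$ on $\Gamma$, which we may take real. Then $L\beta-\ddc V$ is smooth and closed. By the usual $\ddc$-lemma, we can make it harmonic by adding to $v$ the pullback of a smooth form on $X$. We choose $v$ linearly in $\beta$. Summing $\pm v\le C\|\beta\|(\pi_1^*\omega+\pi_2^*\omega)^{j-1}$ over the branches gives the bound on $V$. If $j=1$, then $V$ is the sum of a smooth function over the fibres of $\pi_1$, so it is H\"older continuous.
\end{proof}

\subsection{The blow-up of the diagonal}\label{subsec:blow}

Let $(\sx,\sy):\cB\to X\times X$ be the blow-up of the diagonal $\Delta$, let $E$ be the preimage of $\Delta$, and let $\varpi$ be a K\"ahler form on $\cB$. Choose a metric on $\mathcal O(E)$ for which the canonical section $s_E$ satisfies $u:=\log|s_E|\le-2$. Then $[E]-\ddc u$ is smooth. Let $\Omega$ be the harmonic form in the class of $\Delta$. There are smooth real $(k-1,k-1)$-forms $\xi,\xi'$ on $\cB$, where $\xi$ is closed and has integral one on the fibres of $E\to\Delta$, such that
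\begin{equation}\label{eq:green}
\xi\wedge[E]-\Omega=\ddc(u\xi+\xi');
\end{equation}
see \cite{BGS94} and \cite[\S2]{DS10a}.

For a function $g\ge0$ on $\cB$, let $|g|_*$ be the supremum of its integrals over the fibres of $\sy$. Since $\sy$ is a submersion,
\begin{equation}\label{eq:fibre}
\sy_*(g\,\varpi^{k+j})\le C|g|_*\,\omega^j.
\end{equation}
The restriction $\sy|_E$ is also a submersion, so $s_E$ is locally one of the coordinates along the fibres near $E$. In particular, $|u|$ and $e^{-2u}|u|^{-3/2}$ have finite norm $|\cdot|_*$. For $l\ge2$, define the smooth functions
\[
u_l:=\tfrac12\log(e^{2u}+e^{-2l})\le-1,\qquad w_l:=e^{-2(u_l+l)}\le 1.
\]
We have $w_l\ge1/2$ on $\{|u|\ge l\}$ and $|w_l|_*\le Ce^{-l}$.

\begin{lemma}\label{lem:weights}
For each $w\in\{w_l,|u_l|^{1/2}\}$, there are a smooth closed positive $(1,1)$-form $\sigma_w$ and a function $g$ such that $\ddc\log w\ge-\sigma_w$, $w\,\sigma_w^j\le g\,\varpi^j$ for all $j\geq0$, and $|g|_*\le C$ independently of $l$.
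\end{lemma}

\begin{proof}
Let $\tau:=i\,Ds_E\wedge\overline{Ds_E}$, where $D$ is the Chern connection. Then $0\le\tau\le C\varpi$ and $\tau^2=0$. Differentiation gives
\[
-C\varpi\le\ddc u_l\le C(\varpi+e^{-2l-4u_l}\tau),\qquad\mathrm du_l\wedge\mathrm d^cu_l\le Ce^{-2u_l}\tau.
\]
So $\sigma_w:=C\varpi-\ddc\log w$ is positive for a fixed large $C$. Since $\tau^2=0$, we can take
\[
g=C\bigl(|u|^{1/2}+e^{-2l-4u_l}+e^{-2u}|u|^{-3/2}\bigr).
\]
The middle term has bounded norm because $\int_\C\ep^2(\ep^2+|z|^2)^{-2}$ does not depend on $\ep$.
\end{proof}

\subsection{Entropy and volume}

We view $\Gamma_{0,n}$ in a disjoint union of copies of $X^{n+1}$. There we measure distances by the maximum over the coordinates, and masses by the K\"ahler form $\sum_i\omega_i$. The following lemma is a version of Gromov's argument \cite{Gro03}.

\begin{lemma}\label{lem:gromov}
Let $\nu$ be an ergodic measure on $\hX$, let $0\le j\le k$, and let $c,\ep>0$ and $h_0\in\R$. Suppose that, for infinitely many $n$, we have a set $A_n\subset\Gamma_{0,n}$ with $\nu(A_n)\ge c$ and a positive closed current $S_n$ of bidimension $(j,j)$ with Lelong number at least $c$ on $A_n$. If $S_n$ has mass $O(e^{nh_0})$ on the $\ep$-neighbourhood of $A_n$, then $h(\nu)\le h_0$.
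\end{lemma}

\begin{proof}
Let $t<\ep$ be small. In a product chart, a ball of radius $t/2$ contains a Euclidean ball of comparable radius, with constants independent of $n$. If the centre is in $A_n$, Lelong's inequality bounds its $S_n$-mass from below by a constant times $t^{2j}$. Hence the $t$-separated subsets of $A_n$ have cardinality $O_t(e^{nh_0})$. A Bowen ball for $\hf$ involves only a bounded number of additional coordinates. So $A_n$ is covered by $O(e^{nh_0})$ Bowen balls of length $n$ and of any fixed radius, and we conclude by Katok's entropy formula \cite[Theorem~1.1]{Kat80}.
\end{proof}

We also use Yomdin's reparametrization lemma in its iterated form \cite{Yom87}, \cite[\S3]{Gro87}. Let $\mathbb B$ be the unit ball of $\C^k$.

\begin{theorem}\label{thm:yomdin}
Let $g_1,\dots,g_r:2\mathbb B\to\C^k$ be smooth maps such that the derivatives of $g_j$ of orders $1,\dots,R$ are bounded by $A_j\ge1$. The set of $z\in\mathbb B$ with $g_j\circ\dots\circ g_1(z)\in\mathbb B$ for all $j$ is covered by the images of at most $C_R^{r+1}\prod_jA_j^{5k/R}$ maps $\phi$ defined on $[0,1]^{2k}$, for which the maps $g_j\circ\dots\circ g_1\circ\phi$, $0\le j\le r$, take values in $2\mathbb B$ and have derivative bounded by $1$.
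\end{theorem}

\section{Chains of positive forms and the equilibrium measure}\label{sec:chains}

\subsection{Growth of chains}

\begin{definition}
A \emph{chain of length $s$} is a sequence $W=(W_0,\dots,W_s)$ of positive forms in $\cE$ such that $W_j$ has bidimension $(j,j)$ and $\ddc W_j\ge-W_{j-1}$. We put $W_j=0$ for other indices, and
\[
\|W_j\|:=\int_XW_j\wedge\omega^j,\qquad\|W\|_j:=\sum_{i\le j}\|W_i\|,\qquad\|W\|:=\|W\|_s.
\]
We call $\|W\|$ the \emph{norm} and $\|W_s\|$ the \emph{top mass} of $W$.
\end{definition}

If $W$ is a chain, so are $LW$ and $W\wedge\omega:=(W_{j+1}\wedge\omega)_j$. The latter has length $s-1$, the same top mass as $W$, and no larger norm.

Most of our chains come from a \emph{weighted form} $(Y,\pi,\Phi,\sigma,\Theta)$ of length $s$. Here $\pi:Y\to X$ is as in the definition of $\cE$, the form $\Theta$ has bidimension $(s,s)$, the form $\sigma$ has bidegree $(1,1)$, both are smooth, closed and positive, and $\Phi\ge0$ is a smooth function with $\ddc\log\Phi\ge-\sigma$. Since $\ddc\Phi\ge-\Phi\sigma$, we obtain a chain by setting
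\[
W_j:=\pi_*(\Phi\,\sigma^{s-j}\wedge\Theta).
\]

\begin{lemma}\label{lem:holder}
There is $0<\kappa<1$ such that, for every chain $W$ and every $j$,
\[
\|LW_j\|\le C\int_XW_j\wedge\alpha^j\le C'\|W_j\|^\kappa\,\|W\|_j^{1-\kappa}.
\]
\end{lemma}

\begin{proof}
The first inequality follows from $f_*(\omega^j)\le C\alpha^j$. For the second, assume that $\|W\|_j=1$. By Lemma~\ref{lem:ddc}, $\alpha$ has a H\"older quasi-potential in $\cE$. Subtracting a regularization, we can write $\alpha=\alpha_t+\ddc v_t$ for $0<t\le1$, where $-t\le v_t\le0$ and $\alpha_t\le Ct^{-A}\omega$ for a fixed $A>0$. Put $I_{i,m}:=\int W_i\wedge\alpha^m\wedge\omega^{i-m}$. Integration by parts gives
\[
I_{i,m+1}\le Ct^{-A}I_{i,m}+t\,I_{i-1,m}\qquad\text{for }m<i\le j.
\]
With $t=1$, we see that all $I_{i,m}$ are bounded. Optimizing in $t$ then gives $I_{j,m+1}\le CI_{j,m}^{1/(A+1)}$, and we can take $\kappa=(A+1)^{-k}$.
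\end{proof}

Since the action is simple, there is $\theta_0<1$ such that $\|\sL'^n\|=O(\theta_0^n)$ on $H^{j,j}$ for $j\ne q$, while on $H^{q,q}$ the powers $\sL'^n$ converge with speed $O(\theta_0^n)$ to a projection $P'$ of rank one. The same holds for $\sL$, with a projection $P$ on $H^{p,p}$. We fix $\theta\in(\theta_0,1)$.

\begin{proposition}\label{prop:growth}
For every chain $W$ and every $n\ge0$,
\[
\|L^nW\|\le C\bigl(\theta^n\|W\|+\|W\|_q\bigr),\qquad\|L^nW\|_{q-1}\le C\theta^n\|W\|_{q-1}.
\]
The same holds for $L'$, with $p$ in place of $q$.
\end{proposition}

\begin{proof}
Let $\beta$ be a real harmonic $(j,j)$-form, $j\ge1$. Since $\alpha$ is closed, Lemma~\ref{lem:ddc} gives $L'\beta=\sL'\beta+\ddc V$ with $-C\|\beta\|\alpha^{j-1}\le V\le0$. By Lemma~\ref{lem:holder},
\[
\int LW_j\wedge\beta=\int W_j\wedge\sL'\beta+\int\ddc W_j\wedge V\le\int W_j\wedge\sL'\beta+C\|\beta\|\,\|W\|_{j-1}.
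\]
For $j=0$ the same inequality holds, with $V=0$. Starting from $\beta=\omega^j$ and iterating, we get
\[
\|L^nW_j\|\le C\|\sL'^n\|_{H^{j,j}}\|W_j\|+C\sum_{m<n}\|\sL'^{\,n-1-m}\|_{H^{j,j}}\,\|L^mW\|_{j-1}.
\]
By induction on $j$, this is at most $C(n+1)^j\theta_0^n\|W\|_j$ for $j<q$. It is then at most $C\|W\|_q$ for $j=q$, and at most $C(n+1)^j\theta_0^n\|W\|+C\|W\|_q$ for $j>q$.
\end{proof}

A closed positive form $S\in\cE$ is a chain with one non-zero term. Thus $\|L^nS\|\le C\|S\|$, and $\|L^nS\|\le C\theta^n\|S\|$ unless $S$ has bidimension $(q,q)$. Starting from the function $1$, and alternately pulling back and multiplying by $\omega$, we obtain
\begin{equation}\label{eq:mixed}
d^{-n}\int_{\Gamma_{0,n}}\omega_{i_1}\wedge\dots\wedge\omega_{i_k}\le C\theta^{\,n-(i_{q+1}-i_q)}\qquad\text{for }0=i_0\le i_1\le\dots\le i_k\le i_{k+1}=n.
\end{equation}
In particular, $\vol(\Gamma_{0,n})\le Cn^kd^n$ for $n\ge1$.

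\subsection{Construction of the measure}

For real harmonic forms $\beta'$ and $\beta$ of bidegrees $(q,q)$ and $(p,p)$, set
\[
m^{\beta',\beta}_{a,b}:=d^{a-b}\,x_a^*\beta'\wedge x_b^*\beta,\qquad\ell(\beta',\beta):=\int_X\beta'\wedge P\beta.
\]
We have $|m^{\beta',\beta}_{a,b}|\le C\|\beta'\|\|\beta\|\,m_{a,b}$, and the total mass of $m^{\beta',\beta}_{a,b}$ tends to $\ell(\beta',\beta)$. As $\ell\neq0$, it follows that $c_*:=\ell(\omega^q,\omega^p)>0$.

\begin{proposition}\label{prop:conv}
There is an $\hf$-invariant probability measure $\mu$ on $\hX$ with the following property. Let $G$ be a smooth function on $\Gamma_{a_0,b_0}$ with $\pm\ddc G\le\sum_{i=a_0}^{b_0}c_i\omega_i$, where $c_i\ge0$. If $a\le a_0$, $b\ge b_0$ and $\|\beta\|,\|\beta'\|\le1$, then
\[
\bigl|m^{\beta',\beta}_{a,b}(G)-\ell(\beta',\beta)\mu(G)\bigr|\le C\|G\|_\infty\theta^{\min(a_0-a,\,b-b_0)/2}+C\sum_ic_i\,\theta^{\min(i-a,\,b-i)/2}.
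\]
In particular, $m_{a,b}\to c_*\mu$.
\end{proposition}

\begin{proof}
The form $d^{a-b}(x_b)_*(\omega_i\wedge\omega_a^q)=L'^{\,b-i}(\omega\wedge L'^{\,i-a}\omega^q)$ is closed and positive, and has mass at most $C\theta^{b-i}$. Write $L\beta=\sL\beta+\ddc V$ and integrate by parts. Lemmas~\ref{lem:ddc} and~\ref{lem:holder} give
\begin{equation}\label{eq:step}
\bigl|m^{\beta',\beta}_{a,b+1}(G)-m^{\beta',\sL\beta}_{a,b}(G)\bigr|=d^{a-b}\Bigl|\int_{\Gamma_{a,b}}x_b^*V\wedge\ddc G\wedge x_a^*\beta'\Bigr|\le C\sum_ic_i\theta^{b-i}.
\end{equation}
The left-hand side vanishes if $p=0$. There is a symmetric estimate at the end $a$.

Suppose first that $\beta=P\beta$ and $\beta'=P'\beta'$. Then $m^{\beta',\beta}_{a,b}(G)$ converges, with error at most $C\sum c_i(\theta^{i-a}+\theta^{b-i})$. Since $P$ and $P'$ have rank one, the limit has the form $\ell(\beta',\beta)\mu(G)$, where $\mu$ is a shift-invariant linear functional with $\mu(1)=1$.

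In general, use \eqref{eq:step} to move the ends to the integer parts $a',b'$ of $(a+a_0)/2$ and $(b+b_0)/2$. Then replace $\sL'^{\,a'-a}\beta'$ and $\sL^{b-b'}\beta$ by $P'\beta'$ and $P\beta$, and apply the first case. This proves the estimate. Since $c_*\mu=\lim m_{a,b}$, the functional $\mu$ is positive. Cylinder functions are dense in $\mathcal C(\hX)$, so it defines a probability measure.
\end{proof}

\begin{lemma}\label{lem:gibbs}
\begin{enumerate}
\item The function $\log\delta(x_0)$ is $\mu$-integrable.
\item Let $\Phi>0$ be smooth on $\Gamma_{0,n}$, and let $\sigma$ be a smooth closed positive form with $\ddc\log\Phi\ge-\sigma$. Then
\[
\mu(\Phi)\le Cd^{-n}\int_{\Gamma_{0,n}}\Phi\,(\omega_0+\omega_n+\sigma)^k.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For small $\ep$, put $\phi:=-\log(\chi+\ep)\ge0$ and $\tau:=C\omega-\ddc\phi\ge0$. Apply Proposition~\ref{prop:growth} for $L$ to the chain whose non-zero terms are $\tau\wedge L^b\omega^p$ and $\phi\,L^b\omega^p$. Then apply it for $L'$ to the chain whose non-zero terms are $\tau\wedge\omega^q$ and $\phi\,\omega^q$. We get
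\[
m_{a,b}(\phi(x_0))\le C+C\int\phi\,\omega^q\wedge L^b\omega^p\le C'+C'\int\phi\,\omega^k.
\]
The right-hand side is bounded independently of $\ep$. We conclude by monotone convergence and \eqref{eq:chi}.

(2) Proposition~\ref{prop:growth}, applied to $(\Gamma_{0,b},x_0,\Phi,\sigma,d^{-b}\omega_b^p)$, gives
\[
m_{a,b}(\Phi)\le Cd^{-b}\int_{\Gamma_{0,b}}\Phi\,(\omega_0+\sigma)^q\wedge\omega_b^p.
\]
Now apply it for $L'$ to $(\Gamma_{0,n},x_n,\Phi,\sigma,d^{-n}(\omega_0+\sigma)^q)$, and let $a\to-\infty$ and $b\to+\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:glue}}\label{sec:glue}

\begin{proposition}\label{prop:decouple}
Let $0\le N\le N'$, and let $G$ be a smooth function on $\Gamma_{-N',-N}\times\Gamma_{N,N'}$ with $\pm\ddc G\le\sum_{N\le|i|\le N'}c_i\omega_i$. Viewing $G$ as a function on $\hX\times\hX$, we have
\[
\Bigl|\int G(\hat x,\hat x)\dd\mu(\hat x)-\int G\dd(\mu\otimes\mu)\Bigr|\le C\|G\|_\infty\theta^{N/2}+C\sum_ic_i\theta^{|i|/2}.
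\]
When $N=0$, the index $0$ occurs once for each factor.
\end{proposition}

\begin{proof}
Let $n\ge N'$ and $\Xi:=d^{-2n}\omega_{-n}^q\wedge\omega_n^p$. The space $Y:=\Gamma_{-n,0}\times_X\cB\times_X\Gamma_{0,n}$, defined by $x_0=\sx$ on the left and $\sy=x_0$ on the right, is finite over $\cB$. The preimage of $E$ is a $\Pb^{k-1}$-bundle over $\Gamma_{-n,n}$. It has multiplicity one, since $Y\to\cB$ is unramified at its generic points. So \eqref{eq:green} and the Poincar\'e--Lelong formula on $Y$ give
\begin{equation}\label{eq:cut}
m_{-n,n}(G)-\int_{\Gamma_{-n,0}\times\Gamma_{0,n}}G\,\Xi\wedge\Omega=\int_Y(u\xi+\xi')\wedge\ddc G\wedge\Xi.
\end{equation}
The right-hand side is bounded by $C\sum_ic_iJ_i$, where $J_i:=\int_Y|u|\,\varpi^{k-1}\wedge\omega_i\wedge\Xi$.

\medskip
\noindent\textbf{Claim.} We have $J_i\le C\theta^{|i|}$.
\medskip

By symmetry, we can assume that $i$ is a time of the second factor. We can also assume $q\ge1$, as otherwise $J_i=0$. The closed positive form $S:=L^i(\omega\wedge L^{n-i}\omega^p)$ has mass at most $C\theta^i$. The forms
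\[
W_q:=\sx_*\bigl(|u_l|\,\varpi^{k-1}\wedge\sy^*S\bigr),\qquad W_{q-1}:=\sx_*\bigl((C\varpi+\ddc u_l)\wedge\varpi^{k-1}\wedge\sy^*S\bigr)
\]
make up a chain in which $W_{q-1}$ is closed. The term $\ddc u_l$ does not contribute to the mass, so $\|W\|\le C\|S\|$ by \eqref{eq:fibre}. By monotone convergence, $J_i=\lim_l\|L^nW_q\|$. The claim follows from Proposition~\ref{prop:growth}.

\medskip
By the K\"unneth formula, $\Omega$ is a sum of products of harmonic forms on the two factors. In \eqref{eq:cut}, only the terms $\beta_j\otimes\beta_j'$ with $\beta_j$ of bidegree $(p,p)$ and $\beta_j'$ of bidegree $(q,q)$ contribute. The integral on the left is therefore
\[
\sum_j\bigl(m^{\omega^q,\beta_j}_{-n,0}\otimes m^{\beta_j',\omega^p}_{0,n}\bigr)(G).
\]
Apply Proposition~\ref{prop:conv} in each variable in turn, and let $n\to\infty$. We find that $c_*\int G(\hat x,\hat x)\dd\mu$ and $c'\int G\dd(\mu\otimes\mu)$ differ by at most the stated error, for a constant $c'$ independent of $G$ and $N$. Taking $G=1$ and $N\to\infty$ shows that $c'=c_*$.
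\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
On the ambient manifold of $\Gamma$, choose smooth probability kernels $K_\ep(\gamma,\cdot)$, $0<\ep\le1$, supported in $B(\gamma,\ep)$, whose derivatives in $\gamma$ of order $j\le2$ have total variation $O(\ep^{-j})$. Put $\ep_n:=\theta^{n/8}$. Given two orbits $(\gamma_i)$ and $(\gamma_i')$, draw independent random variables $U_n$, $n\ge0$, with laws $K_{\ep_n}(\gamma_{-n-1},\cdot)\otimes K_{\ep_n}(\gamma'_n,\cdot)$. Let $U$ be the sequence obtained from $(\hat x,\hat x)$, where $\hat x$ has law $\mu$. Let $U'$ be the one obtained from a pair $(\hat y,\hat z)$ with law $\mu\otimes\mu$.

Consider an event depending on $U_N,\dots,U_{N'-1}$, and let $G$ be its probability given the two orbits. This is a smooth function with values in $[0,1]$. If $v_n$ is the component of a tangent vector $v$ along $(\gamma_{-n-1},\gamma_n')$, then
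\[
|\ddc G(v,\bar v)|\le C\Bigl(\sum_{n\ge N}\ep_n^{-1}|v_n|\Bigr)^2\le C'\sum_{n\ge N}(n+1)^2\ep_n^{-2}|v_n|^2.
\]
So Proposition~\ref{prop:decouple} applies with $c_i=C(|i|+1)^2\theta^{-|i|/4}$. As $N'$ is arbitrary, the laws of $(U_n)_{n\ge N}$ and $(U'_n)_{n\ge N}$ are at total variation distance at most $C\theta^{N/8}$.

By Goldstein's maximal coupling theorem \cite{Gol79}, two random sequences in a Polish space can be coupled so that, for every $N$, the probability that they differ at some index $n\ge N$ equals this distance. Take such a coupling. Draw $\hat x$ according to its conditional law given $U$, and $(\hat y,\hat z)$ according to its conditional law given $U'$. When $U_n=U_n'$, the $n$-th coordinates of $\hat x$ and $\hat z$ are $2\ep_n$-close, and so are the $(-n-1)$-th coordinates of $\hat x$ and $\hat y$. The expected distances between these coordinates are thus $O(\theta^{n/8})$, and the theorem follows.
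\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stat}]
(1) For any centre and almost every radius $r$, the points whose distance to the centre lies in $[r-\ep,r+\ep]$ have measure $O(\ep)$. Let $\cP$ be the partition generated by finitely many such balls. By Markov's inequality with $\ep=\rho^{n/2}$, the points $\hf^n\hat x$ and $\hf^n\hat z$ lie in different atoms with probability $O(\rho^{n/2})$. The same holds for $\hf^{-n}\hat x$ and $\hf^{-n}\hat y$. Hence the joint law of the $\cP$-names at times $\le-N$ and at times $\ge N$ is $O(\rho^{N/2})$-close to the product law in total variation. This means that $\cP$ is weak Bernoulli, so it generates a Bernoulli factor \cite{FO70}. An increasing sequence of such partitions generates the Borel sets, and an increasing union of Bernoulli factors is Bernoulli \cite{Orn74}.

(2) By invariance, we can assume that $n_0\le-N$ and $n_1\ge N$, where $N=\lfloor(n_1-n_0)/2\rfloor$. Replace $\hat x$ by $\hat y$ in the first factor and by $\hat z$ in the others. By Jensen's inequality, the error is $O(\rho^{\eta N})\prod\|\varphi_j\|_{\mathcal C^\eta}$. We conclude by independence and induction on $r$.

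(3) Let $\varphi$ be $\eta$-H\"older, and let $(t_n)$ be a finitely supported sequence of vectors with $|t_n|\le1$. The same replacement shows that the covariance of $\exp(i\sum_{n\le-N}t_n\cdot\varphi\circ\hf^n)$ and $\exp(i\sum_{n\ge N}t_n\cdot\varphi\circ\hf^n)$ is $O(\rho^{\eta N})$, uniformly in $(t_n)$. This implies condition (H) of \cite{Gou10}. By \cite[Theorem~1.2]{Gou10}, a bounded centred stationary process satisfying (H) has the stated properties.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The convergence was proved in Proposition~\ref{prop:conv}. Since $\vol(\Gamma_{0,n})\le Cn^kd^n$, Lemma~\ref{lem:gromov} recovers the bound $h(\nu)\le\log d$ of \cite{DS08}. By the ergodic decomposition, it remains to prove that $h(\mu)\ge\log d$, and that $h(\nu)<\log d$ for every ergodic $\nu\ne\mu$. Replacing $f$ by $f^{-1}$ if necessary, we assume that $p\ge1$.

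\subsection{The entropy of \texorpdfstring{$\mu$}{mu}}

We combine Yomdin's lemma with a partition of variable size, as in \cite{Man81,dTV10}. Fix $M,R\ge1$ and a small constant $c_1$ independent of them. Let $t(\hat x)$ be the least integer with
\[
2^{-t(\hat x)}\le\prod_{i=0}^{M-1}c_1\delta(x_i).
\]
By Lemma~\ref{lem:gibbs}(1), $\mu(t)\le CM$. By the bound on the derivatives of branches, the segment $(\gamma_0,\dots,\gamma_{M-1})$ extends to a holomorphic section of $x_0:\Gamma_{0,M}\to X$ over $B(x_0,2^{-t(\hat x)})$. The image of this section is open in $\Gamma_{0,M}$, and $x_M$ varies on it by at most $Cc_1$.

For each value of $t$, cover $X$ by at most $C4^{kt}$ balls $B$ of radius $c2^{-t}$, each lying well inside a chart of a fixed atlas, such that $8B$ has diameter less than $2^{-t}$. Associate with $\hat x$ the integer $t(\hat x)$, the first such ball $B$ containing $x_0$, and the above section $\mathsf s$ over $8B$. There are at most $d_0^M$ sections over each ball. Since $t$ is integrable, these data define a countable partition $\cP$ of finite entropy.

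Let $\hat x$ be a $\mu$-typical orbit, let $(t_j,B_j,\mathsf s_j)$ be the data of $\hf^{jM}\hat x$, and let $n=rM$. By the ergodic theorem, $\sum_{j<r}t_j=r\mu(t)+o(r)$ and $\max_{j<r}t_j=o(r)$. Let $O\subset\Gamma_{0,n}$ be the set of segments whose $j$-th block of length $M$ lies in $\mathsf s_j(2B_j)$ for all $0\le j<r$. Identify each $2B_j$ with $\mathbb B$ by an affine map. Then $x_M\circ\mathsf s_{j-1}$ becomes a holomorphic map $g_j:4\mathbb B\to\C^k$ bounded by $C2^{t_j}$. Cauchy's inequalities and Theorem~\ref{thm:yomdin} give
\[
\int_O\Bigl(\sum_{j=0}^r\omega_{jM}\Bigr)^k\le V_r:=C_R^{r+1}\,2^{(5k/R)\sum_{j<r}t_j},
\]
where $C_R\ge1$ does not depend on $M$.

Choose smooth functions $0\le\phi_j\le1$ of the $j$-th block, equal to $0$ on $\mathsf s_j(B_j)$ and to $1$ outside $\mathsf s_j(2B_j)$, with $\ddc\phi_j\le C4^{t_j}\omega_{jM}$. The function $\Phi:=d^{-n\sum_j\phi_j}$ equals $1$ on the atom $\cP^r(\hat x)$ of $\bigvee_{j<r}\hf^{-jM}\cP$, and is at most $d^{-n}$ outside $O$. Moreover, $\ddc\log\Phi\ge-e^{o(r)}\sum_j\omega_{jM}$. By Lemma~\ref{lem:gibbs}(2),
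\[
\mu(\cP^r(\hat x))\le e^{o(r)}d^{-n}\bigl(V_r+d^{-n}\vol(\Gamma_{0,n})\bigr)\le e^{o(r)}d^{-n}V_r.
\]
The Shannon--McMillan--Breiman theorem yields $Mh(\mu)\ge M\log d-\log C_R-CM/R$. Letting $M\to\infty$ and then $R\to\infty$, we get $h(\mu)\ge\log d$.

\subsection{Measures charging the branch locus}

Let $\nu$ be ergodic with $\nu\{x_0\in Z\}>0$. The function $\log\chi(x_n)$ is not identically $-\infty$ on any component of $\Gamma_{0,2n}$, so
\[
S_{2n}:=\bigl(C\omega_n+\ddc\log\chi(x_n)\bigr)\wedge[\Gamma_{0,2n}]
\]
is a well-defined positive closed current. Its Lelong number is at least the product of those of the two factors \cite[Chapter~III, \S7]{Dem}. By \eqref{eq:chi}, it is therefore bounded below by a positive constant on $A_{2n}:=\{x_n\in Z\}$. By Stokes' theorem and \eqref{eq:mixed}, the mass of $S_{2n}$ is
\[
C\int_{\Gamma_{0,2n}}\omega_n\wedge\Bigl(\sum_i\omega_i\Bigr)^{k-1}\le C'n^k\theta^nd^{2n}.
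\]
Lemma~\ref{lem:gromov} gives $h(\nu)<\log d$.

\subsection{A contracting weight}

Let $G>0$ be a smooth function on $\Gamma_{-N,0}$, and let $\sigma_G$ be a smooth closed positive form with $\ddc\log G\ge-\sigma_G$. This pair acts on weighted forms $\cY=(Y,\pi,\Phi,\sigma,\Theta)$ by
\[
G\cdot\cY:=\bigl(\Gamma_{-N,0}\times_XY,\ x_{-N},\ G\Phi,\ \sigma+\sigma_G,\ d^{-N}\Theta\bigr),
\]
where the fibre product is defined by $x_0=\pi$. We write $\|\cY\|$ for the norm of the chain of $\cY$.

\begin{proposition}\label{prop:block}
Let $\nu\ne\mu$ be an invariant probability measure with $\nu\{x_0\in Z\}=0$. There are $N$, $G$ and $\sigma_G$ such that $\nu(\log G)>-1$ and $\|G\cdot\cY\|\le e^{-3}\|\cY\|$ for every weighted form $\cY$ of length $q$.
\end{proposition}

\begin{proof}
Let $W$ be the chain of $\cY$, and put $\sn:=\|W\|$ and $\se:=\|W\|_{q-1}$. We fix a large $K$ and construct weights on $\Gamma_{-M,0}$ for large $M$. All estimates are uniform in $\cY$, and $o(1)$ refers to $M\to\infty$ with $K$ fixed.

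\medskip
\noindent\textbf{\textit{Step 1.}} \textit{Definition of the weight.}
\medskip

Set $\Lambda:=\theta^{-M/6}$, and define $\ep>0$ by $\kappa^\ep=\theta^{1/24}$, so that $\kappa^{\ep M}=\Lambda^{-1/4}$. Let
\[
\cG:=\bigl\{\#\{0\le i<M:\ \chi(x_{-i})<e^{-\Lambda}\}\le\ep M\bigr\}\subset\Gamma_{-M,0},\qquad\psi:=\Lambda^{-1}\log(\chi+e^{-\Lambda}).
\]
Then $-1\le\psi\le0$, $\ddc\psi\ge-C\omega/\Lambda$, and $\psi\le-1/2$ where $\chi<e^{-\Lambda}$.

Choose a cylinder function $\varphi$ with $\nu(\varphi)=0$ and $\mu(\varphi)=-K-2$. Let $\bar\varphi$ be the average of those translates of $\varphi$ which involve only times in $[-2M/3,-M/3]$. Let $\varrho$ be a smooth convex function which equals $-K$ on $(-\infty,-K-1]$ and equals the identity on $[-K+1,\infty)$. Define
\[
F:=\bar\varphi+\frac AM\sum_{i=0}^{M-1}\psi(x_{-i}),\qquad A:=\frac2\ep\bigl(\|\varphi\|_\infty+K+1\bigr),\qquad G:=e^{\varrho(F)}.
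\]
Since $\psi\to0$ outside $Z$, we have $\nu(\log G)\ge\nu(F)=o(1)$. We also have $G\le C_K$, and $G=e^{-K}$ outside the set $D:=\{\bar\varphi>-K-1\}$. Outside $\cG$ we have $F<-K-1$, so $\varrho'(F)=0$ there. Hence
\begin{equation}\label{eq:curv}
\ddc\log G\ge-\mathbf 1_\cG\,\sigma_G,\qquad\sigma_G:=C_K\Bigl(\sum_{M/3\le i\le2M/3}\omega_{-i}+\frac1\Lambda\sum_{0\le i<M}\omega_{-i}\Bigr).
\end{equation}
Finally, apply Proposition~\ref{prop:conv} to $H:=(\bar\varphi-\mu(\varphi))^2$, which exceeds $1$ on $D$. As $\mu$ is ergodic,
\begin{equation}\label{eq:D}
m_{-M,0}(D)\le c_*\mu(H)+o(1)=o(1).
\end{equation}

\medskip
\noindent\textbf{\textit{Step 2.}} \textit{Let $W'$ be the chain of $G\cdot\cY$. Then $\|W'\|_{q-1}=o(1)\,\sn$.}
\medskip

For $j<q$, bound $G$ by $C_K$ in $\|W_j'\|$ and expand $(\sigma+\sigma_G)^{q-j}$. The term without $\sigma_G$ is $\|L^MW_j\|\le C\theta^M\sn$. Every other term is a multiple of
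\[
d^{-M}\int\Phi\,\sigma^{q-j-m}\wedge\omega_{-i_1}\wedge\dots\wedge\omega_{-i_m}\wedge\omega_{-M}^j\wedge\Theta,\qquad m\ge1,\quad i_1\le\dots\le i_m.
\]
The chain $(L^{i_1}W)\wedge\omega$ has length $q-1$ and norm at most $C\sn$. By Proposition~\ref{prop:growth}, the integral is at most $C\theta^{M-i_1}\sn$. Either $i_1\le2M/3$, or the coefficient of the term is at most $C_K/\Lambda$. The total is therefore at most $C_KM^k(\theta^{M/3}+\Lambda^{-1})\sn$.

\medskip
\noindent\textbf{\textit{Step 3.}} \textit{Cutting at time zero.}
\medskip

Let $Y':=\cB\times_XY$ be defined by $\sy=\pi$, and $Y'':=\Gamma_{-M,0}\times_XY'$ by $x_0=\sx$. On $Y''$, the closed positive form $\Xi:=d^{-M}\omega_{-M}^q\wedge\varpi^{k-1}\wedge\Theta$ has bidimension $(1,1)$. Consider the positive measures
\[
\lambda_\varpi:=\Phi\,\varpi\wedge\Xi,\qquad\lambda_\sigma:=\Phi\,\sigma\wedge\Xi,\qquad\lambda_i:=\Phi\,\omega_{-i}\wedge\Xi\quad(0\le i<M).
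\]
The preimage of $E$ in $Y''$ is a $\Pb^{k-1}$-bundle over $\Gamma_{-M,0}\times_XY$. The integral of $G\Phi\,\Xi$ over it is a fixed positive multiple of $\|W_q'\|$. We have $[E]\le C\varpi+\ddc u$ and $u<0$, while $\ddc(G\Phi)\ge-G\Phi(\sigma+\mathbf 1_\cG\sigma_G)$ by \eqref{eq:curv}. Integrating by parts, we get
\begin{equation}\label{eq:top}
\|W_q'\|\le C\int G\dd\lambda_\varpi+C_K\int|u|\dd\lambda_\sigma+C_K\sum_{M/3\le i\le2M/3}\int_\cG|u|\dd\lambda_i+\frac{C_K}\Lambda\sum_{0\le i<M}\int_\cG|u|\dd\lambda_i.
\end{equation}

\medskip
\noindent\textbf{\textit{Step 4.}} \textit{For $0\le i<M$ and $l\ge2$, we have}
\begin{gather}
\lambda_i(1)\le C(\theta^i\sn+\se),\qquad\lambda_i(|u|^{1/2})+\lambda_\varpi(|u|^{1/2})\le C\sn,\label{eq:E1}\\
\lambda_i(\cG\cap\{|u|\ge l\})\le\exp\bigl(CM\Lambda-\Lambda^{-1/4}l\bigr)\,\sn,\label{eq:E2}\\
\lambda_\sigma(|u|)\le C_M\,\se.\label{eq:E3}
\end{gather}

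Let $(w,\sigma_w)$ be either as in Lemma~\ref{lem:weights} or equal to $(1,0)$. Let $W^w$ be the chain of
\[
(Y',\ \sx,\ w\Phi,\ \sigma+\sigma_w,\ \varpi^{k-1}\wedge\Theta),
\]
which has length $q+1\le k$. Expand its masses in powers of $\sigma$. By Lemma~\ref{lem:weights} and \eqref{eq:fibre}, a term containing exactly $m$ factors $\sigma$ is at most $C\|W_{q-m}\|$. Thus
\[
\|W^w\|\le C\sn,\qquad\|W^1\|_q\le C\se,\qquad\|W^{w_l}_{q+1}\|\le Ce^{-l}\sn.
\]
Now $\lambda_i(w)$ is the top mass of $L^{M-i}((L^iW^w)\wedge\omega)$. Proposition~\ref{prop:growth}, applied with $w=1$ and with $w=|u_l|^{1/2}$, $l\to\infty$, gives the bounds for $\lambda_i$ in \eqref{eq:E1}. The bound for $\lambda_\varpi$ is obtained in the same way, using $\varpi^k\wedge\Theta$ in place of $\varpi^{k-1}\wedge\Theta$ and applying $L^M$.

For \eqref{eq:E2}, let $J\subset\{0,\dots,M-1\}$ omit at most $\ep M$ integers. The integral $\lambda_i\bigl(w_l\prod_{j\in J}\chi(x_{-j})\bigr)$ is the top mass of a weighted form obtained from that of $W^{w_l}$ by $M$ pullbacks and one multiplication by $\omega$. If $j\in J$, then before pulling back from time $-j$ we multiply the weight by $\chi(x_{-j})$ and add $C\omega_{-j}$ to the $(1,1)$-form.

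Suppose that, before one of these pullbacks, the norm is at most $B$ and the top mass is at most $\tau B$, with $\tau\le1$. Afterwards the norm is at most $CB$. If $j\in J$, the top mass is at most $C\tau B$, by \eqref{eq:chi}. If $j\notin J$, it is at most $C\tau^\kappa B$, by Lemma~\ref{lem:holder}. Multiplication by $\omega$ preserves both bounds. We start with $B=C\sn$ and $\tau=e^{-l}$, so
\[
\lambda_i\Bigl(w_l\prod_{j\in J}\chi(x_{-j})\Bigr)\le C^{M+1}\exp(-\kappa^{\ep M}l)\,\sn.
\]
At each point of $\cG\cap\{|u|\ge l\}$, the integrand is at least $e^{-M\Lambda}/2$ for some $J$. Summing over the at most $2^M$ sets $J$ proves \eqref{eq:E2}.

For \eqref{eq:E3}, use $\varpi^{k-1}\wedge\sigma\wedge\Theta$ in place of $\varpi^{k-1}\wedge\Theta$. The chain with weight $w_l$ then has norm at most $C\se$ and top mass at most $Ce^{-l}\se$. The preceding argument with $J=\emptyset$ gives $\lambda_\sigma\{|u|\ge l\}\le C^{M+1}\exp(-\kappa^Ml)\,\se$. Since $|u|\ge2$, integration in $l$ proves \eqref{eq:E3}.

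\medskip
\noindent\textbf{\textit{Step 5.}} \textit{Conclusion.}
\medskip

Put $T:=\Lambda^{3/2}$. Integrating \eqref{eq:E2} over $l\ge T$ gives, for large $M$,
\[
\int_\cG(|u|-T)^+\dd\lambda_i\le\Lambda^{1/4}\exp\bigl(CM\Lambda-\Lambda^{5/4}\bigr)\,\sn\le\Lambda^{-1}\sn.
\]
The function $\min(|u|,T)$ is bounded both by $T^{1/2}|u|^{1/2}$ and by $T$. Since $\theta^{M/3}=\Lambda^{-2}$, we deduce from \eqref{eq:E1} that
\[
\int_\cG|u|\dd\lambda_i\le C\Lambda^{3/4}\sn\quad\text{for all }i,\qquad\int_\cG|u|\dd\lambda_i\le C\Lambda^{-1/2}\sn+CT\se\quad\text{for }i\ge M/3.
\]
As $\Lambda$ grows exponentially with $M$, the last three terms of \eqref{eq:top} are bounded by $o(1)\sn+C_{K,M}\se$.

The first term is at most $Ce^{-K}\sn+C_K\lambda_\varpi(D)$. For any $t\ge2$, we have $\varpi\le C_t(\sx^*\omega+\sy^*\omega)$ on $\{|u|\le t\}$, and this part of $Y''$ embeds in $\Gamma_{-M,0}\times Y$. Using Fubini's theorem there and \eqref{eq:E1} on the complement, we get
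\[
\lambda_\varpi(D)\le C_t\,m_{-M,0}(D)\,\sn+Ct^{-1/2}\sn.
\]
By \eqref{eq:D}, it follows that $\lambda_\varpi(D)=o(1)\sn$. Together with Step~2, this yields
\begin{equation}\label{eq:almost}
\|G\cdot\cY\|\le\bigl(Ce^{-K}+o(1)\bigr)\|W\|+C_{K,M}\|W\|_{q-1}.
\end{equation}

To remove the last term, we first pull $\cY$ back $M'$ times with no additional weight. That is, we set $N:=M+M'$ and translate $G$ and $\sigma_G$ to the times $[-N,-M']$. This does not change $\nu(\log G)$, and it replaces $W$ by $L^{M'}W$ in \eqref{eq:almost}. By Proposition~\ref{prop:growth}, the resulting weight satisfies
\[
\|G\cdot\cY\|\le\bigl(Ce^{-K}+o(1)+C_{K,M}\theta^{M'}\bigr)\|\cY\|.
\]
It suffices to choose $K$, then $M$, and then $M'$ large enough.
\end{proof}

\subsection{End of the proof}

Let $\nu\neq\mu$ be ergodic with $\nu\{x_0\in Z\}=0$, and take $N$ and $G$ from Proposition~\ref{prop:block}. For $n=3rN$, consider the function
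\[
\Phi_r:=\prod_{j=r+1}^{2r}G\circ\hf^{jN}
\]
on $\Gamma_{0,n}$. It involves only the times in $[rN,2rN]$. The function $r^{-1}\log\Phi_r$ is bounded independently of $r$, and its $\nu$-mean exceeds $-1$. So the sets $A_n:=\{\log\Phi_r\ge-3r/2\}$ have $\nu$-measure bounded below. Since $\log G$ is uniformly continuous, there is $\ep>0$ independent of $r$ such that the $\ep$-neighbourhood of $A_n$ in $\Gamma_{0,n}$ is contained in $O_n:=\{\log\Phi_r\ge-2r\}$.

We estimate the integral over $O_n$ of each monomial $\omega_{i_1}\wedge\dots\wedge\omega_{i_k}$, with the notation of \eqref{eq:mixed}. If $i_q>rN$ or $i_{q+1}<2rN$, then \eqref{eq:mixed} bounds it by $C\theta^{rN}d^n$. Otherwise, start from
\[
\bigl(\Gamma_{2rN,n},\ x_{2rN},\ 1,\ 0,\ d^{-rN}\omega_{i_{q+1}}\wedge\dots\wedge\omega_{i_k}\bigr),
\]
which has length $q$ and bounded norm. Applying Proposition~\ref{prop:block} $r$ times, we reach time $rN$ with a chain of norm at most $Ce^{-3r}$. We then pull it back to time $0$, multiplying by $\omega$ at the times $i_q,\dots,i_1$. By Proposition~\ref{prop:growth},
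\[
\int_{O_n}\omega_{i_1}\wedge\dots\wedge\omega_{i_k}\le e^{2r}\int_{\Gamma_{0,n}}\Phi_r\,\omega_{i_1}\wedge\dots\wedge\omega_{i_k}\le Ce^{-r}d^n.
\]
Therefore $\vol(O_n)\le Cn^k(e^{-r}+\theta^{rN})d^n$. Lemma~\ref{lem:gromov}, applied with $S_n=[\Gamma_{0,n}]$, gives $h(\nu)<\log d$. This proves Theorem~\ref{thm:main}.\qed

\appendix
\refstepcounter{section}
\section*{Appendix: Surfaces and an example}

We first specialize our results to surfaces, including the setting of \cite{LV26b}.

\begin{proposition}
Let $X$ be a compact K\"ahler surface, let $f$ and $f^{-1}$ be holomorphic, and suppose that $d_1>\max\{d_0,d_2\}$.
\begin{enumerate}
\item If $\Gamma$ is irreducible, then $f$ has simple action on cohomology.
\item If the action is simple, then $(x_0)_*\mu$ is the normalized product $T^+\wedge T^-$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $v\in H^{1,1}(X,\R)$. On a desingularization of $\Gamma$, the class $\pi_2^*v-d_0^{-1}\pi_1^*f^*v$ is orthogonal to $\pi_1^*H^{1,1}(X,\R)$, which contains a class of positive square. By the Hodge index theorem, its square $d_2v^2-d_0^{-1}(f^*v)^2$ is at most $0$. Let $H$ be the real invariant subspace corresponding to the eigenvalues of modulus greater than $\sqrt{d_0d_2}$. For $v\in H$, we get
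\[
v^2\ge(d_0d_2)^n\bigl((f^*|_H)^{-n}v\bigr)^2\longrightarrow0.
\]
The intersection form is thus non-negative on $H$, and $\dim H\le1$ by the Hodge index theorem on $X$. Since $f^*$ preserves the pseudo-effective cone, $d_1$ is an eigenvalue. As $d_1>\sqrt{d_0d_2}$, the assertion follows.

(2) We have $\|L^jV\|_\infty\le(d_0/d_1)^j\|V\|_\infty$ for continuous functions $V$. By Lemma~\ref{lem:ddc}, the currents $L^n\omega$ therefore have continuous local potentials which converge uniformly, and so do the currents $L'^n\omega$. Their Bedford--Taylor product has no mass on proper analytic sets, so it equals $(x_0)_*m_{-n,n}$. It converges to the product of the limits, which is a positive multiple of $T^+\wedge T^-$.
\end{proof}

\begin{example}\label{ex:none}
Let $\Gamma:=\{(t^2,(t+1)^2):t\in\Pb^1\}\subset\Pb^1\times\Pb^1$. This is an irreducible correspondence with $d_0=d_1=2$, so its entropy is at most $\log2$ by \cite{DS08}. The orbits contained in $\{1,4,\dots,m^2\}$ are the walks on a path with $m$ vertices. Their entropy tends to $\log2$, which is therefore the topological entropy.

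Suppose that an ergodic measure has entropy $\log 2$. It gives no mass to the fixed orbit at infinity. The other orbits are the sequences in $\C$ satisfying $t_{i+1}=\ep_i(t_i+1)$, with $\ep_i=\pm1$ and $\ep_i=1$ when $t_{i+1}=0$. These maps are isometries, so the process $(\ep_i)$ has entropy $\log2$, and the signs are independent and uniform. Then
\[
\ep_0\cdots\ep_{n-1}t_n-t_0=1+\ep_0+\ep_0\ep_1+\dots+\ep_0\cdots\ep_{n-2}
\]
is a simple random walk. This is impossible, because the left-hand side is tight by stationarity. Hence there is no measure of maximal entropy.
\end{example}

\end{document}
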